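\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,mathtools}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Ku}{Ku}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Ddim}{Ddim}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Gr}{Gr}
\newcommand{\Db}{\mathrm D^{\mathrm b}}
\newcommand{\HH}{\mathrm{HH}}
\newcommand{\HN}{\mathrm{HN}}
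\newcommand{\id}{\mathrm{id}}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\PP}{\mathbf P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}

\title[K3 categories and a Belyi theorem]{K3 Categories as Retracts\\and a Belyi Theorem for Derived Categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a smooth projective complex variety \(Z\) of dimension \(n\) is
defined over \(\Qb\) if and only if \(\Db(Z)\) is a retract of \(\Db(\PP^{n+1})\).
A Calabi--Yau category of dimension \(d\) over \(\Qb\) is a retract of
\(\Db(\PP^{d+1})\), whatever the dimension of the variety containing it.
It is a retract of the derived category of a \(d\)-fold precisely when it
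satisfies a case of the generalized Hodge conjecture.
As a consequence, the diagonal dimension of an \(n\)-fold over \(\Qb\) is at most
\(n+1\), with equality if the geometric genus is positive.
The Debarre--Voisin K3 category is always a retract of the derived category of a
surface. Its diagonal dimension is three for a trivector with algebraic
coefficients and four for a very general one.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Geometric setting and main results}

Fix a trivector \(\sigma\in\bigwedge^3(\C^{10})^\vee\), and let
\[
 X\subset\Gr(3,10),\qquad M\subset\Gr(6,10)
\]
be the loci of subspaces on which \(\sigma\) vanishes. We suppose that they are
smooth, of dimensions \(20\) and \(4\). The variety \(M\) is the hyperk\"ahler
fourfold of Debarre--Voisin~\cite{DV}, and \(\Db(X)\) contains a K3 category
\(\Ku(X)\)~\cite{KuCY}. Akazawa~\cite{Ak} constructed a family \(\cE\) of objects
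of \(\Ku(X)\) over \(M\) whose Mukai homomorphism is a Hodge isometry.

The category \(\Ku(X)\) has the Serre functor and the Hodge theory of a surface,
but it is defined on a twentyfold, and for very general \(\sigma\) it is not the
derived category of any variety. One would like to know whether such categories
can nevertheless be obtained from varieties of small dimension. We study this
question for all Calabi--Yau categories, using the following notion.

\begin{dfn}
Let \(\cD\) and \(\cC\) be admissible subcategories of derived categories of
smooth projective varieties. We call \(\cD\) a \emph{retract} of \(\cC\) if there
are Fourier--Mukai functors
\[
 \cD\xrightarrow{\ \Phi\ }\cC\xrightarrow{\ \Psi\ }\cD
\]
such that the kernel of \(\id_{\cD}\) is a direct summand of the kernel of
\(\Psi\Phi\).
\end{dfn}

The answer depends on the field of definition. This is so already for varieties,
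where it takes the form of a Belyi theorem in all dimensions.

\begin{thm}\label{thm:belyi}
Let \(Z\) be a smooth connected projective complex variety of dimension \(n\).
The following are equivalent.
\begin{enumerate}
\item \(Z\) is defined over \(\Qb\).
\item \(\Db(Z)\) is a retract of \(\Db(Y)\) for every smooth projective variety
\(Y\) defined over \(\Qb\) with \(\dim Y>n\).
\item \(\Db(Z)\) is a retract of \(\Db(\PP^{n+1})\).
\item \(\Db(Z)\) is a retract of \(\Db(Y)\) for some smooth projective variety
\(Y\) defined over \(\Qb\).
\end{enumerate}
\end{thm}

By a \emph{Calabi--Yau category of dimension \(d\ge1\)} we mean an admissible
subcategory \(\cD\subset\Db(Z)\) with Serre functor \([d]\), with
\(\HH^0(\cD)=\C\), and with \(\HH^j(\cD)=0\) for \(j<0\). The K3 categories of
cubic fourfolds and of Debarre--Voisin varieties are examples with \(d=2\).
The space \(\HH_d(\cD)\) is a line. Consider the condition that it is generated
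by algebraic cycles from a \(d\)-fold:
\begin{itemize}
\item[(H)] there are a smooth projective variety \(Y\) of dimension \(d\) and a
functor \(\Psi\colon\Db(Y)\to\cD\) such that
\(\Psi_*\colon H^0(Y,\omega_Y)=\HH_d(Y)\to\HH_d(\cD)\) is nonzero.
\end{itemize}
The generalized Hodge conjecture predicts that (H) always holds; see
Remark~\ref{rem:GHC}. Our second result does not involve the dimension of \(Z\).

\begin{thm}\label{thm:CY}
Let \(\cD\) be a Calabi--Yau category of dimension \(d\).
\begin{enumerate}
\item If \(\cD\) is defined over \(\Qb\), then it is a retract of
\(\Db(\PP^{d+1})\).
\item The category \(\cD\) is not a retract of \(\Db(Y)\) when \(\dim Y<d\).
It is a retract of \(\Db(Y)\) for some \(Y\) of dimension \(d\) if and only if
\textup{(H)} holds.
\end{enumerate}
\end{thm}

In particular, every K3 category over \(\Qb\) is a retract of \(\Db(\PP^3)\).

The \emph{diagonal dimension} \(\Ddim\cD\) is the least number of cones needed to
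build the kernel of the identity, up to summands, from external
products~\cite{BF}. For an \(n\)-fold it lies between \(n\) and \(2n\).

\begin{thm}\label{thm:ddim}
Let \(Z\) be a smooth projective variety of dimension \(n\ge1\), and let \(\cD\)
be a Calabi--Yau category of dimension \(d\), both defined over \(\Qb\). Then
\[
 \Ddim\Db(Z)\le n+1,\qquad \Ddim\cD\le d+1.
\]
The first inequality is an equality if \(H^0(Z,\omega_Z)\ne0\), and the second is
an equality if \textup{(H)} holds. On the other hand, \(\Ddim\Db(E^n)=2n\) for an
elliptic curve \(E\) with transcendental \(j\)-invariant.
\end{thm}

It follows that \(\PP^{n+1}\) cannot be replaced by \(\PP^n\) in
Theorem~\ref{thm:belyi}. For the Debarre--Voisin category we obtain the following.

\begin{thm}\label{thm:DV}
Assume that \(X\) and \(M\) are smooth.
\begin{enumerate}
\item Let \(\Sigma\subset M\) be a smooth connected surface that is not
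Lagrangian. Then \(\cE|_{X\times\Sigma}\) exhibits \(\Ku(X)\) as a retract of
\(\Db(\Sigma)\).
\item If \(\sigma\) has algebraic coefficients, then \(\Ku(X)\) is a retract of
\(\Db(\PP^3)\), and \(\Ddim\Ku(X)=3\).
\item If \(\Ku(X)\) is a retract of \(\Db(Y)\) with \(Y\) defined over \(\Qb\),
then \(M\) is defined over \(\Qb\).
\item If the coefficients of \(\sigma\) are algebraically independent over
\(\Q\), then \(\Ddim\Ku(X)=4\).
\end{enumerate}
\end{thm}

We do not prove (H) for an arbitrary K3 category, and we do not address the
equivalence with a twisted K3 surface proposed in~\cite{Ak}. The kernels that
give the retractions from projective space come from an existence theorem in
\(K\)-theory and are not explicit.

\subsection{Belyi's theorem and related results}

Belyi~\cite{Be} showed that a complex curve is defined over \(\Qb\) if and only
if it covers \(\PP^1\) with at most three branch points. The categorical
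counterpart of an \'etale cover is a separable functor, as developed by
Balmer~\cite{Ba}, and the functor \(\Phi\) in a retraction is separable. As in
Belyi's theorem, one direction of Theorem~\ref{thm:belyi} is a rigidity
statement and the other is a construction.

Our construction rests on Goodwillie's theorem~\cite{Go}, which computes the
\(K\)-theory of a nilpotent thickening by cyclic homology over \(\Q\). The
resulting appearance of absolute differential forms in the infinitesimal theory
of cycles is well known from the work of Green--Griffiths~\cite{GG} and
Bloch--Esnault--Kerz~\cite{BEK}. We use the Serre dual statement: on a variety of
dimension \(w\) over \(\Qb\), a nonzero Hochschild cohomology class of degree
\(w-1\) acts nontrivially on some object. We apply this to the class that is
Serre dual to the identity. Testing whether a morphism splits by means of such a
class is a standard device of Auslander--Reiten theory.

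For moduli spaces of sheaves on a K3 surface, and for the variety of lines on a
cubic fourfold, splittings of the monad of a universal family were obtained by
Addington~\cite{Ad} and Markman--Mehrotra~\cite{MM}, who compute the monad.
Theorem~\ref{thm:DV}(1) uses only the action of the family on the holomorphic
two-form, and requires no knowledge of the Ext groups between its members.

The bound \(2n\) for the diagonal dimension goes back to Rouquier~\cite{Ro} and
Ballard--Favero~\cite{BF}. Olander~\cite{Ol} proved that a curve of positive
genus has diagonal dimension two, as conjectured by Elagin--Lunts~\cite{EL}. For
curves the numbers \(n+1\) and \(2n\) coincide. Theorem~\ref{thm:ddim} shows that
in higher dimension both occur. To our knowledge,
Theorems~\ref{thm:belyi} and~\ref{thm:CY} and the bound \(n+1\) are new.

\subsection{Outline of the paper}

Section~\ref{sec:prelim} fixes conventions and gives a criterion for being a
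retract. In Section~\ref{sec:traces}, we detect natural transformations on
objects. Section~\ref{sec:belyi} constructs the retractions and proves
Theorem~\ref{thm:belyi}. Section~\ref{sec:cycles} treats the case \(\dim Y\le d\)
and completes the proof of Theorem~\ref{thm:CY}. The diagonal dimension is
studied in Section~\ref{sec:ddim}, and the Debarre--Voisin category in
Section~\ref{sec:DV}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation and conventions}

The ground field \(k\) is \(\C\), except where we state that it is \(\Qb\).
Varieties are smooth, projective, and connected. Categories carry their dg
enhancements. Thus functors between admissible subcategories are given by
kernels, and a \emph{natural transformation} is a morphism of
kernels~\cite{To}. Every such functor \(\Psi\) has adjoints \(\Psi^L\) and
\(\Psi^R\). If \(S\) is the Serre functor of \(\cD\), then the Serre functor of
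\(\Fun(\cD,\cD)\) is \(F\mapsto SFS\).

A complex category is \emph{defined over \(\Qb\)} if it is the base change of an
admissible subcategory on a variety over \(\Qb\). Spaces of natural
transformations commute with this base change. Hence such a model of a
Calabi--Yau category is again Calabi--Yau. Being a retract is transitive and is
preserved by base change.

We use the following properties of Hochschild homology; see
\cite{CW,KuHH,Po,Sh}. It is additive for semiorthogonal decompositions, satisfies
the K\"unneth formula, and
\[
 \HH_j(Y)\simeq\bigoplus_qH^q(Y,\Omega_Y^{q+j}).
\]
The Mukai pairing between \(\HH_j\) and \(\HH_{-j}\) is perfect, and adjoint
functors induce adjoint maps. An object \(F\) has a class
\(\ch(F)=[\id_F]\in\HH_0\), and a functor acts on \(\HH_*\) by contraction with
the class of its kernel. Finally, \(\HH_j(\cD)=\Hom(S_{\cD}^{-1}[j],\id_{\cD})\),
and for \(\Psi\colon\cC\to\cD\) and \(z\in\HH_j(\cC)\) the class \(\Psi_*z\) is
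the composition
\begin{equation}\label{eq:pushforward}
 S_{\cD}^{-1}[j]\longrightarrow\Psi S_{\cC}^{-1}\Psi^R[j]
 \xrightarrow{\ \Psi z\Psi^R\ }\Psi\Psi^R\longrightarrow\id_{\cD},
\end{equation}
where the outer arrows come from the adjunctions.

\begin{lem}\label{lem:adjoint}
The map \(\Psi_*\) is nonzero on \(\HH_j(\cC)\) if and only if \((\Psi^R)_*\) is
nonzero on \(\HH_j(\cD)\).
\end{lem}

\begin{proof}
By adjointness, the second condition says that \(\Psi_*\) is nonzero on
\(\HH_{-j}(\cC)\). The spaces \(\HH_j\) and \(\HH_{-j}\) are complex conjugate
components of the Hodge structure on topological \(K\)-theory, and \(\Psi\)
induces a morphism of Hodge structures~\cite[Section~5]{Pe}.
\end{proof}

\subsection{A splitting criterion}

Assume that \(\HH^0(\cD)=k\). By Serre duality in \(\Fun(\cD,\cD)\), the space
\(\Hom(\id_{\cD},S_{\cD}^2)\) is one-dimensional. We fix a generator
\[
 \upsilon\colon\id_{\cD}\longrightarrow S_{\cD}^2 .
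\]

\begin{lem}\label{lem:split}
The category \(\cD\) is a retract of \(\cC\) if and only if there is a functor
\(\Psi\colon\cC\to\cD\) such that \(\upsilon\Psi\colon\Psi\to S_{\cD}^2\Psi\) is
nonzero.
\end{lem}

\begin{proof}
If \(\id_{\cD}\) is a summand of \(\Psi\Phi\), then \(\upsilon\) is a summand of
\(\upsilon\Psi\Phi\), so \(\upsilon\Psi\ne0\).

Conversely, let \(\epsilon\colon\Psi\Psi^R\to\id_{\cD}\) be the counit. The
adjunction isomorphism
\[
 \Hom(\Psi,S_{\cD}^2\Psi)\simeq\Hom(\Psi\Psi^R,S_{\cD}^2)
\]
takes \(\upsilon\Psi\) to \(\upsilon\circ\epsilon\). If this element is nonzero,
Serre duality in \(\Fun(\cD,\cD)\) provides \(s\colon\id_{\cD}\to\Psi\Psi^R\) with
\(\upsilon\circ\epsilon\circ s\ne0\). Then \(\epsilon\circ s\) is a nonzero
element of \(\HH^0(\cD)=k\). Hence \(\id_{\cD}\) is a summand of \(\Psi\Psi^R\).
\end{proof}

We transfer this criterion to the ambient variety. Let
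\(i\colon\cD\hookrightarrow\Db(Z)\) be the inclusion, let \(\delta\) and \(i^!\)
be its left and right adjoints, and put \(n=\dim Z\). We consider two cases.
\begin{enumerate}
\item[(a)] \(\cD=\Db(Z)\). We put \(d=n\), \(L=\omega_Z^2\), and
\(\tau=\upsilon\).
\item[(b)] \(\cD\) is Calabi--Yau of dimension \(d\). We put \(L=\omega_Z\).
Using \(i^!S_Z\simeq S_{\cD}\delta\simeq\delta[d]\), we define \(\tau\) as the
composition
\[
 \id\longrightarrow i\delta\xrightarrow{\ i\upsilon\delta\ }i\delta[2d]
 \simeq ii^!S_Z[d]\longrightarrow S_Z[d].
\]
\end{enumerate}
In both cases we have obtained a natural transformation
\begin{equation}\label{eq:tau}
 \tau\colon\id_{\Db(Z)}\longrightarrow(-\otimes L)[n+d].
\end{equation}
In case (b), the unit and the counit become isomorphisms after applying
\(i^!(-)i\). Thus \(i^!\tau i\) is identified with \(\upsilon\). In particular,
\(\tau\ne0\).

\begin{cor}\label{cor:split}
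In cases \textup{(a)} and \textup{(b)}, the category \(\cD\) is a retract of
\(\Db(Y)\) if and only if \((\tau\boxtimes\id_Y)_F\ne0\) for some
\(F\in\Db(Z\times Y)\).
\end{cor}

\begin{proof}
Regard \(F\) as a functor \(\Psi_F\colon\Db(Y)\to\Db(Z)\). The morphism in
question is \(\tau\Psi_F\). If it is nonzero, then \(\upsilon\delta\Psi_F\ne0\),
because \(\tau\) factors through \(i\upsilon\delta\). Conversely, if
\(\upsilon\Psi\ne0\), then \(\tau i\Psi\ne0\), because \(i^!\tau i=\upsilon\).
Now apply Lemma~\ref{lem:split}.
\end{proof}

\subsection{Hochschild homology with coefficients}\label{subsec:coeff}

Let \(W\) be a variety of dimension \(w\), and let \(N\) be a line bundle on
\(W\). Let \(\cA\) be a dg model of \(\Db(W)\), and let \(\cN\) be the
\(\cA\)-bimodule
\[
 \cN(F,F')=\RHom(F,F'\otimes N).
\]
We write \(\HH_*(W;N)\) for the homology of the Hochschild complex
\(C_*(\cA;\cN)\). A morphism \(e\colon F\to F\otimes N[j]\) is a cycle of length
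zero in this complex. We call its class
\[
 [F,e]\in\HH_{-j}(W;N)
\]
the \emph{trace} of \(e\). Traces are additive in exact triangles of pairs
\((F,e)\), formed at the dg level.

\begin{lem}\label{lem:duality}
Let \(L\) be a line bundle on \(W\), and put \(N=L^{-1}\otimes\omega_W\).
There is a perfect pairing
\[
 \Hom\bigl(\id,(-\otimes L)[w-j]\bigr)\times\HH_{-j}(W;N)\longrightarrow k
\]
such that \(\langle\rho,[F,e]\rangle\) is the Serre pairing of \(\rho_F\) and
\(e\). It is compatible with external products.
\end{lem}

\begin{proof}
The first space is the Hochschild cohomology, in degree \(-j\), of \(\cA\) with
coefficients in the bimodule \(\RHom(-,-\otimes L[w])\). Serre duality identifies
this bimodule with the linear dual \(\cN^\vee\), compatibly with external
products. The cochain complex \(C^*(\cA;\cN^\vee)\) is the dual of
\(C_*(\cA;\cN)\). Evaluating a cochain on an object is dual to the inclusion of
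the chains of length zero.
\end{proof}

\section{Traces of first-order deformations}\label{sec:traces}

In this section, \(k=\Qb\).

\subsection{Relative \texorpdfstring{\(K\)}{K}-theory}

For a scheme \(U\) of finite type over a field of characteristic zero, let
\(K^{\mathrm{inf}}(U)\) be the homotopy fiber of the Chern character
\(K(U)\to\HN(U/\Q)\) from nonconnective \(K\)-theory to the negative cyclic
homology of \(\Perf(U)\) over \(\Q\). The composition
\(K_0\to\HN_0\to\HH_0\) sends an object to the class of its identity. We use the
following form of Goodwillie's theorem.

\begin{thm}[{\cite{Go}, \cite[Section~4]{CHSW}}]\label{thm:goodwillie}
If \(U_0\subset U\) is defined by a nilpotent ideal, then
\(K^{\mathrm{inf}}(U)\to K^{\mathrm{inf}}(U_0)\) is an equivalence.
\end{thm}

By the long exact sequence, a class in \(\HN_0(U/\Q)\) that restricts to zero on
\(U_0\) comes from \(K_0(U)\). Since \(\HH_*(\Qb/\Q)=\Qb\), the mixed complexes
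of a \(\Qb\)-linear dg category over \(\Q\) and over \(\Qb\) are
quasi-isomorphic. We may therefore compute \(\HN\) over \(k\). This is the only
place in the construction where the ground field matters.

\begin{prop}\label{prop:traces}
Let \(W\) be a variety over \(\Qb\), and let \(N\) be a line bundle on \(W\).
Every element of \(\HH_{-1}(W;N)\) is the trace of some
\(e\in\Ext^1(F,F\otimes N)\) with \(F\in\Db(W)\).
\end{prop}

\begin{proof}
Let \(W'=\Spec_W(\mathcal O_W\oplus N)\) be the trivial square-zero thickening,
with inclusion \(\iota\colon W\to W'\) and projection \(\pi\colon W'\to W\).
Fix a finite affine cover of \(W\). Let \(\cA\) and \(\cA'\) be the dg categories
of bounded complexes of vector bundles on \(W\) and \(W'\), with \v Cech
complexes as morphism complexes. They are models of \(\Perf(W)\) and
\(\Perf(W')\). The objects \(\pi^*F\) form a full subcategory
\[
 \cB=\cA\oplus\cN\subset\cA',
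\]
which is the trivial square-zero extension of \(\cA\) by \(\cN\). The functor
\(\iota^*\colon\cA'\to\cA\) restricts to the projection \(\cB\to\cA\), and it
makes \(\cN\) an \(\cA'\)-bimodule. Since \(\cB\) contains the powers of an ample
line bundle on \(W'\), its inclusion in \(\cA'\) is a Morita equivalence.

\emph{Step 1: A map that takes Chern characters to traces.}
The projection \(\beta\colon\cB\to\cN\) is a closed derivation, so it defines a
class in \(\HH^1(\cB;\cN)\). By Morita invariance, this class is the restriction
of the class of a cocycle \(\beta'\in C^*(\cA';\cN)\). The cap product with
\(\beta'\), followed by \(\iota^*\), gives
\[
 \theta\colon\HH_0(\cA')\longrightarrow\HH_{-1}(\cA';\cN)
 \longrightarrow\HH_{-1}(\cA;\cN)=\HH_{-1}(W;N).
\]
For \(F'\in\cA'\), the component of arity zero of \(\beta'\) is a class
\(e\in\Ext^1(F,F\otimes N)\), where \(F=\iota^*F'\). As \(\ch(F')\) is a chain of
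length zero, only this component contributes to the cap product. Thus
\begin{equation}\label{eq:theta-ch}
 \theta(\ch(F'))=[F,e].
\end{equation}

\emph{Step 2: A right inverse.}
On the chains of \(\cB\), the map \(\theta\) can be computed with \(\beta\).
Writing \(b_t=a_t+m_t\) with \(a_t\in\cA\) and \(m_t\in\cN\), it is given by
\[
 b_0[b_1|\cdots|b_s]\longmapsto\pm\,a_0m_1[a_2|\cdots|a_s].
\]
Let \(z\in C_{-1}(\cA;\cN)\) be a cycle. We regard it as a cycle in the
normalized Hochschild complex of \(\cB\) and apply Connes' operator \(B\). For a
term \(m[a_1|\cdots|a_s]\) of \(z\), the result is the signed sum of the cyclic
rotations of \(1[m|a_1|\cdots|a_s]\). The map \(\theta\) kills all of them except
the one with \(m\) in the first slot. Normalizing the sign of \(\beta\), we get
\begin{equation}\label{eq:theta-B}
 \theta(Bz)=z.
\end{equation}

\emph{Step 3: Realization by an object.}
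The chain \(Bz\) is killed both by the Hochschild differential and by \(B\).
It therefore defines a class in \(\HN_0(W')\) that lifts \(Bz\in\HH_0(W')\).
Each of its terms has an entry in \(\cN\), so it restricts to zero on \(W\). By
Theorem~\ref{thm:goodwillie}, it comes from \(K_0(W')\). Every element of
\(K_0(W')\) is the class of a perfect complex, so \(Bz=\ch(F')\) in \(\HH_0(W')\)
for some \(F'\in\cA'\). Equations \eqref{eq:theta-ch} and \eqref{eq:theta-B} give
\(z=[F,e]\).
\end{proof}

\subsection{Detection on objects}

\begin{cor}\label{cor:detect}
Let \(W\) be a variety of dimension \(w\) over \(\Qb\), let \(L\) be a line
bundle on \(W\), and let
\[
 \rho\colon\id\longrightarrow(-\otimes L)[w-1]
\]
be a nonzero natural transformation. Then \(\rho_F\ne0\) for some \(F\in\Db(W)\).
\end{cor}

\begin{proof}
By Lemma~\ref{lem:duality}, \(\rho\) is a nonzero linear form on
\(\HH_{-1}(W;L^{-1}\otimes\omega_W)\). By Proposition~\ref{prop:traces}, it is
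nonzero on some trace \([F,e]\). Its value there is the Serre pairing of
\(\rho_F\) and \(e\).
\end{proof}

\section{Retractions and fields of definition}\label{sec:belyi}

\subsection{Construction of the retraction}

\begin{prop}\label{prop:retraction}
Let \(k=\Qb\). Let \(\cD\) be either the derived category of a \(d\)-fold or a
Calabi--Yau category of dimension \(d\). Then \(\cD\) is a retract of \(\Db(Y)\)
for every variety \(Y\) with \(\dim Y>d\).
\end{prop}

\begin{proof}
Suppose first that \(\dim Y=d+1\). Let \(\cD\subset\Db(Z)\) and \(\tau\) be as in
\eqref{eq:tau}, and put \(W=Z\times Y\). The transformation
\(\tau\boxtimes\id_Y\) is nonzero by the K\"unneth formula, and its degree is
\[
 n+d=\dim W-1.
\]
By Corollary~\ref{cor:detect}, it is nonzero on some object of \(\Db(W)\).
Corollary~\ref{cor:split} gives the assertion. If \(y=\dim Y>d+1\), we apply the
case just proved to each consecutive pair in the sequence
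\(\cD,\Db(\PP^{d+1}),\ldots,\Db(\PP^{y-1}),\Db(Y)\).
\end{proof}

\subsection{Kodaira--Spencer classes}\label{subsec:KS}

From now on, \(k=\C\). A derivation \(\partial\) of the field \(\C\) defines a
ring homomorphism
\[
 \exp(t\partial)\colon\C\longrightarrow\C[[t]].
\]
Base change along it turns each category \(\cD\) into a deformation
\(\cD_\partial\) over \(\C[[t]]\). Let \(j^*\) be the restriction to \(t=0\), and
let \(j_*\) be its right adjoint. The last arrow of the triangle
\[
 \id[1]\longrightarrow j^*j_*\longrightarrow\id\longrightarrow\id[2]
\]
is the Kodaira--Spencer class \(\kappa_\partial(\cD)\in\HH^2(\cD)\) of this
deformation. We need three standard properties of such classes.
\begin{enumerate}
\item[(K1)] A functor \(\Phi\colon\cD\to\cC\) extends by base change to
\(\cD_\partial\to\cC_\partial\). Hence
\[
 \Phi\,\kappa_\partial(\cD)=\kappa_\partial(\cC)\,\Phi
 \quad\text{in }\Hom(\Phi,\Phi[2]).
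\]
By \eqref{eq:pushforward}, the map \(\Phi_*\) then intertwines the actions of
the two classes on \(\HH_*\); compare \cite[Section~6]{AT}.
\item[(K2)] For a variety \(Z\), the class \(\kappa_\partial(\Db(Z))\) is the
product of the universal Atiyah class with the usual Kodaira--Spencer class
\(\xi_\partial(Z)\in H^1(Z,T_Z)\)~\cite{HT,KM}. Up to sign, it is the image of
\(\xi_\partial(Z)\) under the injection \(H^1(Z,T_Z)\subset\HH^2(Z)\), and it acts
on \(\bigoplus H^q(Z,\Omega_Z^p)\) by contraction with \(\xi_\partial(Z)\).
\item[(K3)] If a deformation of a dg algebra has constant differential and
product \(\mu+t\nu+\cdots\), then its class is represented, up to sign, by the
bilinear cochain \(\nu\).
\end{enumerate}

\begin{lem}\label{lem:KS-zero}
If \(\cD\) is a retract of \(\Db(Y)\) and \(Y\) is defined over \(\Qb\), then
\(\kappa_\partial(\cD)=0\) for all \(\partial\).
\end{lem}

\begin{proof}
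Since \(\partial\) vanishes on \(\Qb\), the deformation of \(Y\) is trivial. By
(K1), we have \(\Phi\kappa_\partial(\cD)=0\). The transformation
\(\kappa_\partial(\cD)\) is a summand of \(\Psi\Phi\kappa_\partial(\cD)\), so it
vanishes too.
\end{proof}

\begin{lem}\label{lem:descent}
If \(\xi_\partial(Z)=0\) for all \(\partial\), then \(Z\) is defined over
\(\Qb\).
\end{lem}

\begin{proof}
This is classical. Choose a smooth projective family \(\mathcal Z\to U\) over a
smooth irreducible affine \(\Qb\)-scheme such that \(Z\) is the fiber at a
complex point \(u\) lying over the generic point. Every derivation of
\(\Qb(U)\) extends to \(\C\), so the Kodaira--Spencer map of the family vanishes
at the generic point. After shrinking \(U\), vector fields on \(U\) lift to
\(\mathcal Z\). The family is then analytically locally trivial over the
connected manifold \(U(\C)\). By GAGA, \(Z\) is isomorphic to the fiber at a
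point of \(U(\Qb)\).
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{thm:belyi}]
Proposition~\ref{prop:retraction} and base change to \(\C\) show that (1) implies
(2). Clearly (2) implies (3), and (3) implies (4). Assume (4). By
Lemma~\ref{lem:KS-zero} and (K2), all the classes \(\xi_\partial(Z)\) vanish.
Lemma~\ref{lem:descent} gives (1).
\end{proof}

\begin{cor}
A smooth cubic fourfold \(Z\) is defined over \(\Qb\) if and only if \(\Ku(Z)\)
is a retract of \(\Db(\PP^3)\).
\end{cor}

\begin{proof}
One direction is Proposition~\ref{prop:retraction}. For the other,
Lemma~\ref{lem:KS-zero} gives \(\kappa_\partial(\Ku(Z))=0\). Applying (K1) to the
inclusion and using (K2), we see that \(\xi_\partial(Z)\) annihilates
\(\HH_2(\Ku(Z))=H^{3,1}(Z)\). Griffiths' infinitesimal Torelli theorem gives
\(\xi_\partial(Z)=0\), and Lemma~\ref{lem:descent} applies.
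\end{proof}

\section{Retracts of minimal dimension and algebraic cycles}\label{sec:cycles}

In this section, \(\cD\subset\Db(Z)\) is a Calabi--Yau category of dimension
\(d\).

\subsection{From cycles to retractions}

\begin{prop}\label{prop:H-to-retract}
Let \(\Psi\colon\Db(Y)\to\cD\) be a functor such that \(\Psi_*\) is nonzero on
\(\HH_d(Y)\). Then \(\id_{\cD}\) is a direct summand of \(\Psi\Psi^R\).
\end{prop}

\begin{proof}
Choose \(z\in\HH_d(Y)\) with \(\Psi_*z\ne0\). Since
\(S_{\cD}^{-1}[d]\simeq\id_{\cD}\), formula \eqref{eq:pushforward} presents
\(\Psi_*z\) as an endomorphism of \(\id_{\cD}\) that factors through
\(\Psi\Psi^R\). It is invertible because \(\HH^0(\cD)=\C\).
\end{proof}

\subsection{From retractions to cycles}

A direct summand of a kernel need not be visible in its \(K\)-class, so the
converse is not formal. We find the required cycles on a spectral cover of \(Y\).

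\begin{prop}\label{prop:retract-to-H}
Suppose that \(\cD\) is a retract of \(\Db(Y)\), where \(y=\dim Y\le d\). Then
\(y=d\), and \textup{(H)} holds.
\end{prop}

\begin{proof}
Put \(W=Z\times Y\), and let \(N\) be the pullback of \(\omega_Y\) to \(W\). The
transformation \(\tau\boxtimes\id_Y\) has degree \(\dim W-(y-d)\). By
Corollary~\ref{cor:split}, Serre duality, and Lemma~\ref{lem:duality}, there is a
morphism \(e\colon F\to F\otimes N[y-d]\) with
\begin{equation}\label{eq:nonzero}
 \langle\tau\boxtimes\id_Y,[F,e]\rangle\ne0 .
\end{equation}

\emph{Step 1: Reduction to sheaves.}
As \(y-d\le0\), the morphism \(e\) restricts canonically to each truncation of
\(F\) for the standard t-structure. By additivity of traces, we may assume that
\(F\) is a sheaf. Sheaves have no Ext groups in negative degrees, so
\eqref{eq:nonzero} forces \(y=d\).

\emph{Step 2: Spectral covers.}
Let \(T\to Y\) be the total space of \(\omega_Y\). Pairs consisting of a coherent
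sheaf \(F\) and a morphism \(F\to F\otimes N\) are the same as coherent sheaves
on \(Z\times T\) with proper support. The trace is a homomorphism on the
Grothendieck group of this abelian category.

This group is generated by the classes \(R(\id\times g)_*F'\), where
\(g\colon Y'\to T\) is a morphism from a variety of dimension at most \(d\) and
\(F'\in\Db(Z\times Y')\). Indeed, it is generated by the structure sheaves of the
integral proper subschemes \(\Gamma\subset Z\times T\). The image of \(\Gamma\)
in \(T\) is proper, hence finite over \(Y\). Let \(Y'\) be a projective
resolution of this image, and let \(\Gamma'\subset Z\times Y'\) be the strict
transform of \(\Gamma\). Then \(R(\id\times g)_*\mathcal O_{\Gamma'}\) differs
from \(\mathcal O_\Gamma\) by sheaves with support of smaller dimension, and we
conclude by induction.

We may therefore assume that \((F,e)\) in \eqref{eq:nonzero} comes from such
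\(g\) and \(F'\). The morphism \(g\) consists of \(f\colon Y'\to Y\) and a section
\(s\in H^0(Y',f^*\omega_Y)\). We have \(F=R(\id\times f)_*F'\), and \(e\) is
induced by multiplication by \(s\).

\emph{Step 3: The K\"unneth component.}
The functor \(Rf_*\), together with the transformation
\(Rf_*\to Rf_*(-)\otimes\omega_Y\) given by \(s\), induces a graded map
\[
 \lambda\colon\HH_*(Y')\longrightarrow\HH_*(Y;\omega_Y),
\]
and \([F,e]=(\id\otimes\lambda)\ch(F')\). The linear form in \eqref{eq:nonzero} is
the tensor product of the form \(\langle\tau,-\rangle\) on \(\HH_d(Z)\) and a
form on \(\HH_{-d}(Y;\omega_Y)\). The restriction of \(\tau\) to the
semiorthogonal complement \(\ker\delta\) is zero. By additivity of Hochschild
homology, \(\langle\tau,-\rangle\) factors through
\(\delta_*\colon\HH_d(Z)\to\HH_d(\cD)\).

It follows from \eqref{eq:nonzero} that \((\delta_*\otimes\id)\ch(F')\) has a
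nonzero component in
\[
 \HH_d(\cD)\otimes\HH_{-d}(Y').
\]
In particular, \(\dim Y'=d\). This component gives the action on \(\HH_d(Y')\) of
the functor \(\delta\Psi_{F'}\colon\Db(Y')\to\cD\). Hence (H) holds.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:CY}]
Part (1) follows from Proposition~\ref{prop:retraction} by base change. Part (2)
combines Propositions~\ref{prop:H-to-retract} and~\ref{prop:retract-to-H}.
\end{proof}

\begin{rem}\label{rem:GHC}
Let \(H\) be the smallest rational Hodge substructure of the topological
\(K\)-theory of \(\cD\) whose complexification contains the line \(\HH_d(\cD)\).
It is simple of level \(d\). We normalize its weight to be \(d\), so that it
embeds in \(\bigoplus_pH^{d+2p}(Z,\Q)(p)\). If (H) holds, then \(H\) lies in the
image of \(H^d(Y,\Q)\) under an algebraic correspondence from a \(d\)-fold. Its
projection to \(H^{d+2p}(Z,\Q)\) is then supported in codimension \(p\), which is
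the generalized Hodge conjecture for \(H\). Conversely, that conjecture and the
weak Lefschetz theorem make \(H\) a summand of \(H^d(Y,\Q)\) for some \(d\)-fold
\(Y\), and the Hodge conjecture for \(Y\times Z\) then gives (H).
\end{rem}

\section{The diagonal dimension}\label{sec:ddim}

\subsection{The length of Hochschild classes}

For an object \(P\), let \(\langle P\rangle_{r+1}\) be the class of objects
obtained from \(P\) by finite sums, shifts, summands, and at most \(r\) cones.
Then \(\Ddim\cD\) is the least \(r\) such that
\[
 \id_{\cD}\in\langle\RHom(G,-)\otimes G'\rangle_{r+1}\subset\Fun(\cD,\cD)
\]
for some \(G,G'\in\cD\). Composing a functor \(\RHom(G,-)\otimes G'\) with
\(\Phi\) and \(\Psi\) gives \(\RHom(\Phi^LG,-)\otimes\Psi G'\). Therefore
\begin{equation}\label{eq:monotone}
 \Ddim\cD\le\Ddim\cC\qquad\text{if \(\cD\) is a retract of \(\cC\)}.
\end{equation}
Beilinson's resolution gives \(\Ddim\Db(\PP^m)\le m\), and for every variety we
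have \(\Ddim\Db(Y)\le2\dim Y\)~\cite{BF}.

\begin{lem}\label{lem:length}
Suppose that \(\Ddim\cD\le r\). Then \(\cD\) has a generator whose dg
endomorphism algebra \(A\) has the following properties.
\begin{enumerate}
\item Every class in \(\HH_*(A)\) is represented by a cycle in
\(\bigoplus_{p\le r}A\otimes A[1]^{\otimes p}\).
\item Every Hochschild cocycle of \(A\) whose components of arity at most \(r\)
vanish is a coboundary.
\end{enumerate}
\end{lem}

\begin{proof}
Take a generator that contains \(G\) and \(G'\) as summands. Then the diagonal
bimodule \(A\) lies in \(\langle A\otimes A\rangle_{r+1}\). Let \(\mathrm{Bar}\) be
its bar resolution, filtered by length. Each map
\[
 \mathrm{Bar}/\mathrm{Bar}_{\le p-1}\longrightarrow
 \mathrm{Bar}/\mathrm{Bar}_{\le p},\qquad p\ge0,
\]
is zero on cohomology, because the augmented bar resolution is split exact over
\(\C\). By the ghost lemma~\cite{Ro}, a composition of \(r+1\) such maps vanishes
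on \(\langle A\otimes A\rangle_{r+1}\). Hence
\(\mathrm{Bar}\to\mathrm{Bar}/\mathrm{Bar}_{\le r}\) is zero in the derived
category of bimodules. Tensoring with \(A\) gives (1), and taking morphisms to
\(A\) gives (2).
\end{proof}

\subsection{Two lower bounds}

\begin{prop}\label{prop:lower-forms}
Let \(K\) be the function field of a complex variety. Suppose that a
\(\C\)-linear functor \(\cD\to\Perf(K)\) induces a nonzero map
\[
 \HH_j(\cD)\longrightarrow\HH_j(K/\C)=\Omega^j_{K/\C}
\]
for some \(j\ge1\). Then \(\Ddim\cD\ge j+1\).
\end{prop}

\begin{proof}
Suppose that \(\Ddim\cD\le j\), and choose \(A\) as in Lemma~\ref{lem:length}.
The functor gives a homomorphism of dg \(\C\)-algebras
\(A\to\Lambda=\End_K(V)\), where \(V\) is a complex of \(K\)-vector spaces with
finite-dimensional cohomology \(\overline V\). We may assume that
\(\overline V\ne0\).

The length filtration gives natural convergent spectral sequences from the
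Hochschild homology of the graded algebras \(H^*A\) and \(H^*\Lambda\) to that of
\(A\) and \(\Lambda\). The algebra \(H^*\Lambda=\End_K(\overline V)\) is a graded
matrix algebra. Its Hochschild homology in length \(p\) is
\(\Omega^p_{K/\C}\), placed in internal degree zero. Thus \(\HH_j(\Lambda)\)
equals its graded piece of length \(j\). By Lemma~\ref{lem:length}(1), the image
of \(\HH_j(A)\) is contained in the image of the part of length \(j\) of
\begin{equation}\label{eq:graded}
 \HH_*(H^*A)\longrightarrow\HH_*(\End_K(\overline V)).
\end{equation}

Let \(J\) be the radical of the finite-dimensional graded algebra \(H^*A\). Let
\(P\subset\End_K(\overline V)\) be the subalgebra that preserves the filtration
\(J^\bullet\overline V\), and let \(P\to P_0\) be the projection to the product of
its diagonal blocks. Since \(P\) is block triangular, this projection induces an
isomorphism on Hochschild homology. The composition \(H^*A\to P\to P_0\) factors
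through \(H^*A/J\). The latter is a product of graded matrix algebras over
\(\C\), so it has no Hochschild homology in positive length. Hence
\eqref{eq:graded} vanishes in length \(j\), contrary to the hypothesis.
\end{proof}

\begin{prop}\label{prop:lower-KS}
If \(\kappa_\partial(\cD)^m\ne0\) for some derivation \(\partial\) of \(\C\), then
\(\Ddim\cD\ge2m\).
\end{prop}

\begin{proof}
Let \(r=\Ddim\cD\), and choose \(A\) as in Lemma~\ref{lem:length}. Choose a
homogeneous basis of \(A\) such that the differential sends each basis vector to
a basis vector or to zero. In this basis, the deformation \(A_\partial\) has
constant differential, and each structure constant \(c\) of the product is
replaced by \(c+t\,\partial c+\cdots\). By (K3), \(\kappa_\partial(\cD)\) is
represented by a cochain of arity two. Its \(m\)-th cup power has arity \(2m\).
Lemma~\ref{lem:length}(2) gives \(2m\le r\).
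\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ddim}]
The upper bounds follow from Proposition~\ref{prop:retraction} and
\eqref{eq:monotone}. If \(H^0(Z,\omega_Z)\ne0\), we apply
Proposition~\ref{prop:lower-forms} to the restriction to the generic point of
\(Z\), with \(j=n\). If (H) holds for \(\Psi\colon\Db(Y)\to\cD\), then
\((\Psi^R)_*\colon\HH_d(\cD)\to H^0(Y,\omega_Y)\) is nonzero by
Lemma~\ref{lem:adjoint}. We apply the same proposition to \(\Psi^R\) followed by
the restriction to the generic point of \(Y\).

Finally, let \(j(E)\) be transcendental, and choose \(\partial\) with
\(\partial j(E)\ne0\). Then \(\kappa=\kappa_\partial(\Db(E))\) is nonzero, and
\(\kappa^2=0\) because \(\HH^4(E)=0\). The class of \(E^n\) is the sum of the
\(n\) copies of \(\kappa\). Its \(n\)-th power is
\(n!\,\kappa^{\boxtimes n}\ne0\). Proposition~\ref{prop:lower-KS} and the general
upper bound give \(\Ddim\Db(E^n)=2n\).
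\end{proof}

\section{The Debarre--Voisin category}\label{sec:DV}

The category \(\Ku(X)\) has Serre functor \([2]\) and the Hochschild homology of a
K3 surface, so it is a Calabi--Yau category of dimension two in our sense. It is
the orthogonal complement of a collection of homogeneous bundles, and is
therefore defined over \(\Qb\) when \(\sigma\) is; see \cite[Section~2]{Ak}.

Let \(p,q\) be the projections from \(X\times M\) to \(X,M\), and consider
\[
 \Phi_{\cE}=Rq_*R\mathcal Hom(\cE,p^*-)\colon\Ku(X)\longrightarrow\Db(M).
\]
Fix a generator \(z\) of \(\HH_2(\Ku(X))\). The component of \(\Phi_{\cE*}z\) in
\(H^0(M,\Omega_M^2)\) is the image of \(z\) under the Mukai homomorphism. By
\cite[Theorem~1.1]{Ak}, this component is a symplectic form \(\eta\) on \(M\).

\begin{proof}[Proof of Theorem~\ref{thm:DV}]
(1) Let \(\Phi\) be \(\Phi_{\cE}\) followed by the restriction to \(\Sigma\). Then
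\(\Phi_*z=\eta|_\Sigma\ne0\). By Lemma~\ref{lem:adjoint}, the left adjoint
\(\Psi=\Phi^L\) is nonzero on \(\HH_2(\Sigma)\). By
Proposition~\ref{prop:H-to-retract}, the identity is a summand of \(\Psi\Phi\).

A smooth intersection of two very ample divisors is not Lagrangian, by the weak
Lefschetz theorem. Thus (H) holds for \(\Ku(X)\), and \eqref{eq:monotone} gives
\begin{equation}\label{eq:four}
 \Ddim\Ku(X)\le4 .
\end{equation}

(2) This follows from Theorems~\ref{thm:CY}(1) and~\ref{thm:ddim}, since (H)
holds.

(3) Write \(\kappa=\kappa_\partial(\Ku(X))\) and \(\xi=\xi_\partial(M)\). By (K1)
and (K2), the component of \(\Phi_{\cE*}(\kappa^mz)\) in
\(H^m(M,\Omega_M^{2-m})\) is
\begin{equation}\label{eq:contract}
 \pm\,\xi^m\mathbin{\lrcorner}\eta,\qquad m=1,2.
\end{equation}
Under the hypothesis of (3), Lemma~\ref{lem:KS-zero} gives \(\kappa=0\), and so
\(\xi\mathbin{\lrcorner}\eta=0\). Since \(\eta\) identifies \(T_M\) with
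\(\Omega_M^1\), we get \(\xi=0\) for every \(\partial\).
Lemma~\ref{lem:descent} applies.

(4) Under the isomorphism \(H^1(M,T_M)\simeq H^{1,1}(M)\), the quadratic map
\[
 \xi\longmapsto\xi^2\mathbin{\lrcorner}\eta\in H^2(M,\mathcal O_M)\simeq\C
\]
is a nonzero multiple of the Beauville--Bogomolov form. It is nondegenerate on
this \(21\)-dimensional space, so it does not vanish on any subspace of dimension
\(20\). The Debarre--Voisin family is defined over \(\Q\), and its
Kodaira--Spencer map has generic rank \(20\)~\cite{DV}. As the coefficients of
\(\sigma\) are algebraically independent, the rank at \(\sigma\) is \(20\), and
every tangent vector to the space of trivectors at \(\sigma\) has the form
\(\partial\sigma\) for some derivation \(\partial\) of \(\C\). The image of
\(\partial\sigma\) is \(\xi_\partial(M)\). Hence \eqref{eq:contract} is nonzero for
\(m=2\) and a suitable \(\partial\), and then \(\kappa^2\ne0\).
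Proposition~\ref{prop:lower-KS} and \eqref{eq:four} give \(\Ddim\Ku(X)=4\).
\end{proof}

\begin{thebibliography}{CHSW08}

\bibitem[Add16]{Ad} N.~Addington, \emph{New derived symmetries of some
hyperk\"ahler varieties}, Algebr. Geom. \textbf{3} (2016).

\bibitem[AT14]{AT} N.~Addington and R.~Thomas, \emph{Hodge theory and derived
categories of cubic fourfolds}, Duke Math. J. \textbf{163} (2014).

\bibitem[Aka26]{Ak} R.~Akazawa, \emph{K3 categories and Mukai homomorphisms for
Debarre--Voisin varieties}, arXiv:2611.04602.

\bibitem[BF12]{BF} M.~Ballard and D.~Favero, \emph{Hochschild dimensions of
tilting objects}, Int. Math. Res. Not. (2012).

\bibitem[Bal11]{Ba} P.~Balmer, \emph{Separability and triangulated categories},
Adv. Math. \textbf{226} (2011).

\bibitem[Bel79]{Be} G.~V. Belyi, \emph{On Galois extensions of a maximal
cyclotomic field}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{43} (1979).

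\bibitem[BEK14]{BEK} S.~Bloch, H.~Esnault, and M.~Kerz, \emph{Deformation of
algebraic cycle classes in characteristic zero}, Algebr. Geom. \textbf{1} (2014).

\bibitem[CW10]{CW} A.~C\u{a}ld\u{a}raru and S.~Willerton, \emph{The Mukai
pairing, I: a categorical approach}, New York J. Math. \textbf{16} (2010).

\bibitem[CHSW08]{CHSW} G.~Corti\~nas, C.~Haesemeyer, M.~Schlichting, and
C.~Weibel, \emph{Cyclic homology, cdh-cohomology and negative \(K\)-theory},
Ann. of Math. \textbf{167} (2008).

\bibitem[DV10]{DV} O.~Debarre and C.~Voisin, \emph{Hyper-K\"ahler fourfolds and
Grassmann geometry}, J. Reine Angew. Math. \textbf{649} (2010).

\bibitem[EL21]{EL} A.~Elagin and V.~A. Lunts, \emph{Three notions of dimension
for triangulated categories}, J. Algebra \textbf{569} (2021).

\bibitem[Goo86]{Go} T.~G. Goodwillie, \emph{Relative algebraic \(K\)-theory and
cyclic homology}, Ann. of Math. \textbf{124} (1986).

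\bibitem[GG05]{GG} M.~Green and P.~Griffiths, \emph{On the tangent space to the
space of algebraic cycles on a smooth algebraic variety}, Ann. of Math. Stud.
157, Princeton Univ. Press, 2005.

\bibitem[HT10]{HT} D.~Huybrechts and R.~Thomas, \emph{Deformation-obstruction
theory for complexes via Atiyah and Kodaira--Spencer classes}, Math. Ann.
\textbf{346} (2010).

\bibitem[Kuz09]{KuHH} A.~Kuznetsov, \emph{Hochschild homology and semiorthogonal
decompositions}, arXiv:0904.4330.

\bibitem[Kuz19]{KuCY} A.~Kuznetsov, \emph{Calabi--Yau and fractional Calabi--Yau
categories}, J. Reine Angew. Math. \textbf{753} (2019).

\bibitem[KM09]{KM} A.~Kuznetsov and D.~Markushevich, \emph{Symplectic structures
on moduli spaces of sheaves via the Atiyah class}, J. Geom. Phys. \textbf{59}
(2009).

\bibitem[MM15]{MM} E.~Markman and S.~Mehrotra, \emph{Integral transforms and
deformations of K3 surfaces}, arXiv:1507.03108.

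\bibitem[Ola]{Ol} N.~Olander, \emph{The diagonal dimension of curves}, preprint.

\bibitem[Per22]{Pe} A.~Perry, \emph{The integral Hodge conjecture for
two-dimensional Calabi--Yau categories}, Compos. Math. \textbf{158} (2022).

\bibitem[Pol14]{Po} A.~Polishchuk, \emph{Lefschetz type formulas for
dg-categories}, Selecta Math. \textbf{20} (2014).

\bibitem[Rou08]{Ro} R.~Rouquier, \emph{Dimensions of triangulated categories},
J. K-Theory \textbf{1} (2008).

\bibitem[Shk13]{Sh} D.~Shklyarov, \emph{Hirzebruch--Riemann--Roch-type formula
for DG algebras}, Proc. Lond. Math. Soc. \textbf{106} (2013).

\bibitem[To\"e07]{To} B.~To\"en, \emph{The homotopy theory of dg-categories and
derived Morita theory}, Invent. Math. \textbf{167} (2007).

\end{thebibliography}

\end{document}
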